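# The refined holomorphic anomaly equations and the conifold gap for Nekrasov partition functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Krefl–Walcher and Huang–Klemm for $SU(N)$ gauge theory with at most $2N$ fundamental hypermultiplets, in four and five dimensions, to all orders in independent parameters $\epsilon_1,\epsilon_2$. The free energies are polynomials in the propagators, satisfy the refined holomorphic anomaly equations, and have the predicted conifold gap. We deduce the same statements for local $\mathbb P^2$, defined as the blow-down limit of local $\mathbb F_1$.

## 1. Introduction

### 1.1 The problem and earlier work

Expand the logarithm of the Nekrasov partition function as $\sum(\epsilon_1+\epsilon_2)^{2n}(\epsilon_1\epsilon_2)^{g-1}F^{(n,g)}$. In 2010, Krefl–Walcher [KW] and Huang–Klemm [HK] conjectured three properties of the $F^{(n,g)}$ (see also [HKK]): finite generation, a refined holomorphic anomaly equation, and a gap at conifold points. The best previous results I know are these.

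- The leading term is the Seiberg–Witten prepotential [NO, NY]. The terms with $n+g=1$ are known in several cases [NY, GNY].
- For $\epsilon_1+\epsilon_2=0$ and toric threefolds, the anomaly equation follows from the remodelling theorem [EO, FLZ] and [EMO]. For local $\mathbb P^2$ see also [LP, CI]. The unrefined gap was proved for local $\mathbb P^2$ in [Br], and for topological recursion on toric mirror curves in [CCFZ].
- For $\epsilon_2=0$, finite generation and the anomaly equation for local $\mathbb P^2$ are proved in [BFGW].
- For independent $\epsilon_1,\epsilon_2$, Brini–Schuler [BS] prove finite generation, the anomaly equation and the leading conifold term for their refined Gromov–Witten series of local $\mathbb P^2$. Its equality with the sheaf-counting series is conjectural. Sun [Su] studies the consistency of the conjecture with the blowup equations.

To my knowledge, none of the three properties was known to all orders for a Nekrasov function with $N\ge2$ and independent $\epsilon_1,\epsilon_2$.

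The method comes from Borot–Chidambaram–Umer [BCU]. They start from constraints that hold as formal series in the energy scale, use them to continue the correlators to a ramified curve, and solve them there by a uniqueness argument. We apply this idea to Nekrasov's $qq$-character identity [Ne].

Several other ideas have precedents. The identity of [Ne] was used as a loop equation in [BGG]. Similar pole structures and variational formulas occur in refined topological recursion [KO, Os]. The anomaly is viewed as dependence on a polarisation, following [Wi, ABK, EMO].

### 1.2 Definitions

Fix $N\ge2$. Put $\epsilon=(\epsilon_1+\epsilon_2)/2$, $\hbar=\epsilon_1\epsilon_2$ and $\partial=d/dx$. We treat two cases together.

| | 4d | 5d |
|---|---|---|
| $[x]$ | $x$ | $2\sinh(x/2)$ |
| $X$ | $x$ | $e^x$ |
| "infinity" | $X=\infty$ | $X=0,\infty$ |
| $M(x)$ | $\sum_{j=0}^{2N}M_jx^j$ | $\sum_{j=-N}^NM_jX^j$ |
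| $\mathcal P$ | span of $1,\dots,x^{N-2}$ | span of $X^{j-N/2}$, $0<j<N$ |
| $P_{\rm top}$ | $(1+M_{2N})x^N+M_{2N-1}x^{N-1}$ | $(1+M_N)X^{N/2}+(-1)^N(1+M_{-N})X^{-N/2}$ |

The function $M$ encodes the coupling, the masses (its zeros) and the Chern–Simons level.

**The free energy.** Let $a_1+\dots+a_N=0$ and $P_a=\prod_\alpha[x-a_\alpha]$. In an $N$-tuple $\lambda$ of partitions, the box $(i,j)\in\lambda^\alpha$ has centre $c=a_\alpha+(i-\frac12)\epsilon_1+(j-\frac12)\epsilon_2$. Put $E=\sum e^{a_\alpha}$ and $K=\sum_c e^{c-\epsilon}$, and let $*$ negate exponents. The tangent character is
$$\chi_\lambda=EK^*+e^{2\epsilon}KE^*-(1-e^{\epsilon_1})(1-e^{\epsilon_2})KK^*=\textstyle\sum_w e^w .$$
Define
$$Z_\lambda=(-1)^{N|\lambda|}\frac{\prod_cM(c)}{\prod_w[w]},\qquad F^{\rm inst}=\hbar\log\sum_\lambda Z_\lambda .$$
Let
$$D=\frac{4\sinh(\epsilon_1\partial/2)\sinh(\epsilon_2\partial/2)}{\hbar\,\partial^2},\qquad D^{-1}=\sum_{h\ge0}b_h\partial^h .$$
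Thus $b_h$ has degree $h$ in $\epsilon_1,\epsilon_2$ and vanishes for odd $h$. The usual perturbative part is
$$F^{\rm pert}=\sum_{\alpha<\beta}\big(2\cosh(\epsilon\partial)D^{-1}\partial^{-2}\log[x]\big)\big|_{x=a_\alpha-a_\beta}-\sum_\alpha(D^{-1}\partial^{-2}\log M)(a_\alpha).$$
Choices of logarithms and primitives affect only the term of degree $0$ and a constant in degree $2$. Let $F_h$ be the part of $F=F^{\rm pert}+F^{\rm inst}$ of degree $h$ in $\epsilon_1,\epsilon_2$. It collects the $F^{(n,g)}$ with $2n+2g=h$.

**The curve.** Choose a basis $p_i$ of $\mathcal P$ and put $P=P_{\rm top}+\sum u_ip_i$. The Seiberg–Witten curve $\Sigma$ is
$$Y+M/Y=P,\qquad y=Y-M/Y,\qquad y^2=\Delta:=P^2-4M .$$
Let $\iota$ be its hyperelliptic involution. In 5d with $N$ odd, $P,Y,y$ are $X^{1/2}$ times rational functions, and we call them rational too.

Let $\mathcal B$ be the space of $(u,M)$ with $M_{2N}\ne1$ (4d) or $M_{\pm N}\ne1$ (5d). Let $\mathcal B^\circ\subset\mathcal B$ be the affine open set where the $2N$ roots of $\Delta$ are distinct. There $\Sigma$ has genus $N-1$.

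The *weak coupling region* consists of $M$ in a small ball about $0$ and $a$ in a small polydisc on which the $X(a_\alpha)$ are distinct. Take disjoint discs $\mathbb D_\alpha$ around the $a_\alpha$, and let $\Omega$ be the complement in the $X$-sphere of smaller concentric closed discs. Each smaller disc contains two roots of $\Delta$. Over $\Omega$ the curve has two sheets $\Omega^\pm$, with $Y/P_a$ close to $1$ on $\Omega^+$. Let $A_\alpha\subset\Omega^+$ lift $\partial\mathbb D_\alpha$; we may vary its radius. The equations
$$a_\alpha=\frac1{2\pi i}\oint_{A_\alpha}x\,d\log Y\tag{1}$$
define a holomorphic function $u(a,M)$, because at $M=0$ they say $P=P_a$. We write $\partial_i=\partial/\partial u_i$, taken at fixed $M$ and $x$.

**Propagators.** Equip $H^1(\Sigma)$ with the algebraic pairing
$$\langle\xi,\xi'\rangle=\frac1{2\pi i}\sum_{\alpha<N}\Big(\oint_{A_\alpha}\xi\oint_{B_\alpha}\xi'-\oint_{B_\alpha}\xi\oint_{A_\alpha}\xi'\Big),$$
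where $A_\alpha,B_\alpha$ form a symplectic basis. The forms $\nu_i=-p_i\,dx/y=-\partial_i\log Y\,dx$ are a basis of holomorphic differentials. Since $\mathcal B^\circ$ is affine, we can choose algebraic de Rham classes $\eta^i$ on it with $\langle\nu_i,\eta^j\rangle=\delta_i^j$ and $\langle\eta^i,\eta^j\rangle=0$.

A *frame* is a Lagrangian subspace of $H_1(\Sigma,\mathbb Q)$. Its *propagator* is the symmetric matrix $S$ for which the classes $\eta_S^i=\eta^i-S^{ij}\nu_j$ vanish on the frame. The default frame is the span of the $A_\alpha$. We shall see that the $S^{ij}$, $i\le j$, are algebraically independent. Hence $\mathcal R=\mathcal O(\mathcal B^\circ)[S]$ is a polynomial ring; we adjoin $\epsilon_1,\epsilon_2$ to its scalars. For a symmetric matrix $\sigma$, let $\partial_\sigma$ be the derivative in $S$ in the direction $\sigma$.

Write the Gauss–Manin connection as $\partial_k\nu_i=\gamma_{ki}^j\nu_j-C_{kij}\eta^j$. Then $C$ is the Yukawa coupling. Taking $A$-periods shows that
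$$\Gamma^j_{ki}=\gamma^j_{ki}-C_{kil}S^{lj}$$
are the Christoffel symbols of the flat connection $\nabla$ with affine coordinates $a_\alpha$.

**Conifold points.** Let $\mathcal N\subset\mathcal B$ be the locus where $\Delta$ has one double root $x_0$, its other roots are simple, and $M(x_0)\ne0$. Near $\mathcal N$, a small circle around $x_0$ lifts to the vanishing cycle $A_0$. Put $t=\frac1{2\pi i}\oint_{A_0}x\,d\log Y$, which is defined up to sign. It is a local equation of $\mathcal N$: the $\partial_it$ are the residues of the $\nu_i$ at the node, and these do not all vanish.

### 1.3 Results

Put $F_+=\sum_{h\ge2}F_h$ and
$$H_\sigma=\tfrac12\sigma^{ij}\big(\hbar\,\nabla_i\partial_jF_++\partial_iF_+\,\partial_jF_+\big).$$
In $\nabla_kH_\sigma$, the matrix $\sigma$ is contracted after differentiating.

**Theorem A.** $F^{\rm inst}$ is a power series in $\epsilon_1,\epsilon_2$, and all its coefficients converge in the weak coupling region. Moreover:

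**(a) Finite generation.** For $h\ge2$ we have $\partial_iF_h\in\mathcal R$. For $h\ge3$ and each fixed $M$, these are the derivatives of a polynomial $\widehat F_h$ in $S$ whose coefficients are rational in $u$, with poles only on the discriminant. So $F_h=\widehat F_h$ up to a term independent of $a$.

**(b) Anomaly equation.** In $\mathcal R$, degree by degree,
$$\partial_\sigma\partial_kF_+=\nabla_kH_\sigma+\tfrac12\hbar\,\sigma^{ij}C_{ijk}.\tag{2}$$
For $h\ge4$,
$$\partial_\sigma\widehat F_h=\tfrac12\sigma^{ij}\Big(\hbar\,\nabla_i\partial_jF_{h-2}+\sum_{l=2}^{h-2}\partial_iF_l\,\partial_jF_{h-l}\Big).\tag{3}$$

**(c) Gap.** At any point of $\mathcal N$, evaluate $S$ in any frame containing $A_0$. Then $d_u(F_h+b_h\partial_t^{h-2}\log t)$ is holomorphic for $h\ge2$. That is, in this frame,
$$F_2=\frac{\epsilon_1^2+\epsilon_2^2}{24}\log t+O(1),\qquad \widehat F_h=\frac{(h-3)!\,b_h}{t^{h-2}}+O(1)\quad(h\ge3).$$

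**(d) Completeness.** Equation (2) and the gap determine $d_uF_h$ from the lower terms, up to $d_u$ of a polynomial in $u$. That ambiguity is fixed by the boundedness of the Taylor coefficients in $M$ of $F_h^{\rm inst}$ as $a\to\infty$ in generic real directions. For odd $h$, $F_h$ is independent of $a$.

In 4d with $N=2$, this covers four-point Virasoro blocks at arbitrary central charge [AFLT]. In 5d with $N=2$ and $M=q$ or $qX$, it covers local $\mathbb F_0$ and $\mathbb F_1$. Their refined stable pair series, divided by the fibre contribution, are these instanton sums [Zh]. Local $\mathbb P^2$ is Theorem B in §8.

*Example.* In 4d take $P=x^2-u$, $M=\frac14$, $(\epsilon_1,\epsilon_2)=(1,0)$ and $a=a_1$. One can choose $\eta$ so that $S=a/(4\,\partial_ua)$. The theorem gives
$$F_4=\frac{u^2S}{288(u^2-1)^2}-\frac{7u}{720(u^2-1)^2}-\frac{u}{960(u^2-1)}=\frac1{1440a^2}-\frac1{128a^6}+\cdots,$$
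in agreement with the perturbative and one-instanton terms.

## 2. The formal loop equations

Write $E_\lambda=E-(1-e^{\epsilon_1})(1-e^{\epsilon_2})K=\sum\pm e^w$ and put $Y_\lambda(x)=\prod[x-w]^{\pm1}$. This function has simple zeros at $c-\epsilon$ for the addable boxes of $\lambda$, and simple poles at $c+\epsilon$ for the removable boxes. If $\lambda'$ is $\lambda$ with a box of centre $c$ added, then $\chi_{\lambda'}-\chi_\lambda=e^{\epsilon-c}E_\lambda+e^{\epsilon+c}E_{\lambda'}^*$. Therefore
$$Z_{\lambda'}\operatorname{Res}_{c+\epsilon}Y_{\lambda'}=-Z_\lambda M(c)/Y_\lambda'(c-\epsilon).$$
So the poles of $\sum_\lambda Z_\lambda\big(Y_\lambda(x+\epsilon)+M(x)/Y_\lambda(x-\epsilon)\big)$ cancel in pairs. This is Nekrasov's identity [Ne]. It holds for any $M$ holomorphic near the $a_\alpha$.

Put $\wp(x)=[x]^{-2}=-\partial^2\log[x]$ and $\phi_\lambda(x)=\sum_c\wp(x-c)$. Then $\log Y_\lambda=\log P_a+\hbar D\phi_\lambda$. Using cumulants for the normalised weights $Z_\lambda$, define
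$$W_n(x_1,\dots,x_n)=\hbar\,\langle\phi(x_1)\cdots\phi(x_n)\rangle_{\rm cum}+\delta_{n,1}D^{-1}\log P_a(x_1).$$
Whenever we expand in $q$, we first replace $M$ by $qM$. So far the $W_n$ are formal series in $q$.

Let $I=\{1,\dots,n\}$, take parameters with $\tau_i^2=0$, and put $V(x)=\sum_i\tau_i\wp(x-x_i)$. Apply Nekrasov's identity to $Me^V$. By the cumulant expansion, the expectation of $Y_\lambda(x)^{\pm1}$ is $\exp U^\pm(x)$, where
$$U^\pm(x)=\sum_{l\ge1}\sum_{J\subset I}\frac{(\pm1)^l\hbar^{l-1}}{l!}\,\tau_J\,(D_1\cdots D_lW_{l+|J|})(x,\dots,x,x_J).$$
Here $\tau_J=\prod_{j\in J}\tau_j$, and $D_j$ acts on the $j$-th argument. We obtain the loop equation:
$$\mathcal T=e^{U^+(x+\epsilon)}+M(x)e^{V(x)}e^{U^-(x-\epsilon)}\quad\text{has no poles at }x=a_\alpha .\tag{4}$$

**Lemma 1.** We have $W_n=\sum_{h\ge0}W_{h,n}$ with $W_{h,n}$ a homogeneous polynomial of degree $h$ in $\epsilon_1,\epsilon_2$. Likewise $F^{\rm inst}=\sum_{h\ge0}F_h^{\rm inst}$.

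*Proof.* Put $\epsilon_i=se_i$ with $e_1/e_2$ irrational and expand in $s$. At order $q^r$, all $W_n$ have a pole in $s$ of order at most $2r$. For $r\ge1$, the coefficient of $q^rs^h$ is, in each variable, a finite combination of derivatives of the $\wp(x-a_\alpha)$. Such a combination $f$ has no residues, so it is determined by the polar parts of $P_af$ at the $a_\alpha$.

The coefficient of $q^rs^h\tau_I$ in $\mathcal T$ is $P_a(x)$ times the coefficient of $q^rs^h$ in $W_{n+1}(x,x_I)$, plus terms involving smaller $r$, or the same $r$ and smaller $h$. Induction on $r$ and then $h$ shows that this coefficient of $W_{n+1}$ vanishes for $h<0$, and is otherwise a homogeneous polynomial of degree $h$ in $e_1,e_2$. Finally,
$$q\partial_qF^{\rm inst}=\hbar\langle|\lambda|\rangle=\sum_\alpha\frac1{2\pi i}\oint_{A_\alpha}x\,(W_1-D^{-1}\log P_a)\,dx .\qquad\square\tag{5}$$

The proof also shows that
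$$\oint_{A_\alpha}W_{h,n}\,dx_1=0\qquad\text{for }(h,n)\ne(0,1).\tag{6}$$

## 3. Analytic continuation

Call $f$ *negligible* if $f\,dx$ is holomorphic at infinity. The $q$-coefficients of the cumulants are negligible.

In degree $0$, (4) says that $Y=e^{W_{0,1}}$ satisfies $Y+M/Y=P$ for some formal series $u$. As $W_{0,1}-\log P_a$ has no residues, (1) holds. So $u$ is the Taylor series of $u(a,M)$.

Let $T_{h,I}$ be the coefficient of $\tau_I$ in degree $h$ of $\mathcal T$, and let $T^-_{h,I}$ be that of its second summand. For $(h,n)\ne(0,0)$,
$$T_{h,I}=y\,W_{h,n+1}(x,x_I)+R_{h,I}.$$
Here $R_{h,I}$ is linear in $Y$ and $M/Y$. It is polynomial in the $\wp(x-x_i)$ and in the *lower* correlators and their derivatives, with repeated arguments set equal to $x$. "Lower" means $W_{h',n'}$ with $h'+n'\le h+n$. The function $W_{0,1}$ occurs only differentiated. In each monomial, each $x_i$ occurs in exactly one factor.

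Put $\rho=\partial\log P_a$. Both $\partial\rho$ and $\partial\log(P/P_a)$ are negligible. So $\sum_hT_{h,\emptyset}/P_a$ and $P(x+\epsilon)/P_a$ both equal $e^{\epsilon\rho}P/P_a$ modulo negligible terms. For $I\ne\emptyset$, the function $T_{h,I}/P_a$ is negligible, and the polar part of $T_{h,I}$ at $x_i$ is that of $\wp(x-x_i)T^-_{h,I\setminus i}(x)$.

Let $\kappa(x)=1/[x]$, except in 5d with $N$ even, where $\kappa(x)=e^{x/2}/[x]$. Set
$$T^0_{h,\emptyset}=\frac{\epsilon^h\partial^hP}{h!},\qquad T^0_{h,I}=\sum_{i\in I}\partial_{x_i}\big(\kappa(x-x_i)\,T^-_{h,I\setminus i}(x_i)\big)\quad(I\neq\emptyset).$$
Comparing poles and growth gives $T_{h,I}-T^0_{h,I}\in\mathcal P$. Hence
$$W_{h,n+1}(x,x_I)=\frac{T^0_{h,I}-R_{h,I}+p(x)}{y},\qquad p\in\mathcal P.\tag{7}$$
The element $p$ depends on $x_I$ and is fixed by (6). Indeed, the $A$-period matrix of the $\nu_i$ is invertible at $M=0$, hence throughout the weak coupling region.

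**Proposition 2.** Let $(h,n)\ne(0,1)$. The series $W_{h,n}$ converges on $(\Omega^+)^n$ throughout the weak coupling region. When $\Sigma$ is smooth, it extends to a symmetric rational function of $(z_1,\dots,z_n)\in\Sigma^n$. Its poles lie on the loci
$$y(z_i)=0,\qquad Y(z_i)=0,\qquad z_i\text{ over infinity},\qquad z_i=\iota z_j.\tag{8}$$
Off these loci it is jointly holomorphic in $z_1,\dots,z_n,a,M$, even at values of $M$ where $\Sigma$ is singular.

*Proof.* Convergence follows by induction from (6) and (7). There are no poles on the diagonals of $(\Omega^+)^n$, because the $q$-coefficients have none.

Suppose the lower correlators are rational. By (7), $W=W_{h,n+1}$ is a rational function plus a function lying in $\mathcal P/y$ in the first variable. By symmetry this holds in every variable. Let $\pi_i$ project onto $\mathcal P/y$ in the $i$-th variable, by interpolation at $N-1$ generic points. Then each $(1-\pi_i)W$ is rational, and so is
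$$W=\pi_0\cdots\pi_nW+\sum_i\pi_0\cdots\pi_{i-1}(1-\pi_i)W .$$
The poles are read off from (7), symmetry, and regularity on the diagonals.

Since $\Sigma\setminus\iota A_\alpha$ is connected, (6) continues to all positions of the other variables off $\iota A_\alpha$. So the recursion holds on all of $\Sigma^{n+1}$, with the circles $A_\alpha$ adjusted to avoid the $x_i$. Its operations preserve joint holomorphy, whether or not $\Sigma$ is smooth. The apparent poles on diagonals are absent for generic $M$, hence removable. $\square$

By (5), each $F_h^{\rm inst}$ is holomorphic in the weak coupling region. This proves the first assertion of Theorem A.

**Lemma 3.** In the weak coupling region, the two roots of $\Delta$ in $\mathbb D_\alpha$ coincide if and only if $M(a_\alpha)=0$.

*Proof.* If they coincide, $Y$ extends holomorphically from $A_\alpha$ to $\mathbb D_\alpha$. It has one zero there, which is $a_\alpha$ by (1). So $M=Y(P-Y)$ vanishes at $a_\alpha$. The coincidence locus is thus a nonempty hypersurface inside the connected smooth hypersurface $M(a_\alpha)=0$, and the two are equal. $\square$

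**Lemma 4.** Let $M$ be generic.

1. For $(h,n)\ne(0,1)$, the form $W_{h,n}dx_1$ is holomorphic over infinity. If also $(h,n)\ne(1,1)$, it has no residue at the zeros of $Y$.
2. We have $W_{1,1}=\epsilon\,\partial\log(Y/y)$ and $W_{0,2}\,dx_1dx_2=\mathsf B(z_1,\iota z_2)$, where $\mathsf B$ is the Bergman kernel with zero $A$-periods.

*Proof.* (1) On both sheets, $Y/P_a$ and $y/P_a$ are holomorphic and nonzero at infinity. So $\partial\log Y-\rho$ is negligible. If the lower correlators other than $W_{0,1}$ are negligible, the computation preceding (7) shows that $(T^0_{h,I}-R_{h,I})/P_a$ is negligible. Hence so is $W_{h,n+1}$.

Near a zero of $Y$, subtract $D^{-1}\log M(x+\epsilon)$ from $W_1$, and mark the resulting quantities with a tilde. Then
$$\mathcal T=M(x+2\epsilon)e^{\tilde U^+(x+\epsilon)}+e^{V(x)}e^{\tilde U^-(x-\epsilon)} .$$
At this point $\mathcal T$ is regular, and $e^{\tilde W_{0,1}}=Y/M$ and $y$ are regular and nonzero. By induction all $\tilde W_{h,n}$ are regular. The subtracted term of degree $h$ is a multiple of $\partial^h\log M$, which has no residue for $h\ge2$.

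(2) We have $R_{1,\emptyset}=\epsilon P\,\partial\log Y$, and the stated function satisfies (6) and (7). Next, $R_{0,\{1\}}=\wp(x-x_1)M/Y$. By (7) and part 1, the only pole of $W_{0,2}\,dx_1dx_2$ is a double pole at $z_1=\iota z_2$ with leading coefficient $1$. Its $A$-periods vanish. $\square$

## 4. Periods

Take $M$ generic. Let $\mathcal D$ be a Jordan domain containing all the discs, whose closure avoids infinity and the zeros of $M$. For a variation $\delta M$ at fixed $a$, choose $f$ on $\overline{\mathcal D}$ with $f'=\delta M/M$. Then $\delta\log Z_\lambda=\frac1{2\pi i}\oint_{\partial\mathcal D}f\phi_\lambda\,dx$. Hence
$$\delta W_n(z_I)=\frac1{2\pi i}\oint_{\partial\mathcal D}f(x)\,W_{n+1}(z,z_I)\,dx,\tag{9}$$
with the contour on $\Omega^+$. By continuation this holds for all $z_i$ above $\mathcal D$.

**Lemma 5.** Let $A$ be $A_\alpha$ or $\iota A_\alpha$.

1. For $(h,n)\ne(0,1),(1,1)$, the form $W_{h,n}dx_1$ has zero integral over $A$ and no residue at $z_1=\iota z_j$.
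2. For $n\ge2$ and $(h,n)\ne(0,2)$, we have $\oint_A\big(\oint_BW_{h,n}dx_2\big)dx_1=0$ for every closed contour $B$.

*Proof.* Put each variable on one of the sheets $\Omega^\pm$ and expand in $q$. On both sheets, $Y$, $M/Y$ and $\partial\log Y$ are holomorphic at $q=0$, and $y\to\pm P_a$. So the recursion gives convergent expansions. Their coefficients are rational, with poles in $\mathcal D^n$ only at $x_i=a_\alpha$ and $x_i=x_j$.

Call a function *exact in $x_J$* if it is $\prod_{j\in J}\partial_{x_j}$ of a meromorphic function on the appropriate power of $\mathcal D$.

*Step 1. Every coefficient of $W_{h,n+1}(x,x_I)$ is exact in $x_I$.* We use induction and (7). Exactness in $x_J$ survives differentiation in the other variables. It also survives setting those variables equal, by taking a Laurent coefficient of the primitive along the diagonal.

Each monomial of $R_{h,I}$ is therefore a product of factors exact in disjoint sets of variables whose union is $x_I$. The same reasoning applies to $T^-_{h,I\setminus i}$, so $T^0_{h,I}$ is exact in $x_I$. Dividing by $y$ preserves exactness. So does taking the residues at $x=a_\alpha$ that determine $p$.

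*Step 2. Coefficients of positive order in $q$ are exact in all variables.* Apply (9) with $\delta=q\partial_q$ and $f=x$. In each order, the right side is a sum of residues at $x=a_\alpha$ and $x=x_i$. Taking these residues commutes with the $\partial_{x_j}$, so Step 1 applies.

*Step 3. Order zero.* The $\iota$-invariance of $T_{h,I}$ expresses $W_{h,n+1}(z,z_I)+W_{h,n+1}(\iota z,z_I)$ through lower correlators. Together with symmetry, this determines the values on all sheets from those on $\Omega^+$.

At $q=0$, the second summand of $\mathcal T$ vanishes on $\Omega^+$ and the first vanishes on $\Omega^-$. With superscripts indicating sheets, the solution at leading order in $q$ is
$$DW_1^+=\log P_a(x),\qquad DW_1^-=\log\frac{qM(x+\epsilon)}{P_a(x+2\epsilon)},\qquad DW_2^{-+}=\wp(x_1-x_2+\epsilon).$$
Here $W_2^{+-}$ is given by symmetry, and all other correlators vanish. Indeed, both sheets then give $\mathcal T=P_a(x+\epsilon)\prod(1+\tau_i\wp(x-x_i))$, with the product over those $i$ for which $z_i\in\Omega^-$.

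These terms are exact in all variables unless $(h,n)$ is $(0,1)$, $(1,1)$ or $(0,2)$. The $(0,2)$ term is exact in each variable separately. This proves part 1.

*Step 4.* Let $G(z_1,z_2)$ be the integral of $W_{h,n}dx_2$ along $B$, from its base point to $z_2$. By part 1, it does not matter on which side the path passes $\iota z_1$.

The function $\oint_AG\,dx_1$ of $z_2$ starts at $0$ and is locally constant off $\iota A$, again by part 1. When $z_2$ crosses $\iota A$, it jumps by $\pm2\pi i\operatorname{Res}_{z_1=\iota z_2}G\,dx_1$. This residue is a linear differential expression in the polar coefficients of $W_{h,n}$ along $z_1=\iota z_2$. It vanishes for any function exact in $(x_1,x_2)$, hence in every order of $q$. This proves part 2. $\square$

From now on, the *period* of a form $\omega$ means the period of its odd part $\frac12(\omega-\iota^*\omega)$. Odd forms have no residues at branch points. By Lemmas 4 and 5, for $(h,n)\ne(0,1),(1,1)$ the odd part of $W_{h,n}dx_1$ has no residues at all. It defines a class
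$$[W_{h,n}]\in H^1(\Sigma)$$
with zero $A$-periods. By analytic continuation in $M$, this holds whenever $\Sigma$ is smooth. The periods of $W_{1,1}dx$ are locally constant in the parameters, by Lemma 4.

## 5. Special geometry to all orders

Let $\delta W_{h,n}$ be meromorphic functions with poles only on (8). Let $\delta T_{h,I}$ be the first-order variation they induce in the coefficients of $\mathcal T$. Call $\delta W$ *admissible* if each $\delta T_{h,I}$ is $\iota$-invariant in $z$, has finite poles only at the $x_i$, and becomes negligible on division by $P_a$.

**Lemma 6.** An admissible variation with zero $A$-periods in the first variable is zero.

*Proof.* For a lowest nonzero term we have $y\,\delta W_{h,n+1}=\delta T_{h,I}$. The left side is regular at $z=z_i$, so $\delta T_{h,I}\in\mathcal P$. Then $\delta W_{h,n+1}dx$ is a holomorphic form with zero $A$-periods, a contradiction. $\square$

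Use $a_1,\dots,a_{N-1}$ as coordinates, and write $\partial_\alpha=\partial/\partial a_\alpha$.

**Proposition 7.** For $n\ge1$ we have $\partial_\alpha W_{h,n}=\oint_{B_\alpha}W_{h,n+1}\,dx_{n+1}$.

*Proof.* The left side is admissible, by differentiating $T_{h,I}-T^0_{h,I}\in\mathcal P$.

For the right side, note that $T_{h,I\cup\{n+1\}}$ is the variation of $T_{h,I}$ induced by $\delta W_l=W_{l+1}(\,\cdot\,,z_{n+1})$, plus $\wp(x-x_{n+1})T^-_{h,I}$. The last term integrates to zero over $B_\alpha$. So does the term $i=n+1$ of $T^0_{h,I\cup\{n+1\}}$, which is a total derivative. What remains has the form required for admissibility.

For $(h,n)\ne(0,1)$, both sides have zero $A$-periods by §4. For $(h,n)=(0,1)$, both sides times $dx$ have period $-2\pi i\,\delta_{\alpha\beta}$ over $A_\beta$, $\beta<N$, by (1) and Lemma 4. Now apply Lemma 6. $\square$

The next step extends this to the free energy, including its perturbative part.

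**Proposition 8.** For $h\ge2$ we have $\partial_\alpha F_h=\oint_{B_\alpha}W_{h,1}\,dx$.

*Proof.* Let $\partial_{12}$ be the derivative in the direction $(1,-1,0,\dots,0)$ of $a$. Let $\mathcal D'$ be a Jordan domain containing $\mathbb D_1,\mathbb D_2$ and avoiding the other discs. Suppose $M$ has no zeros on $\overline{\mathcal D'}$. Choose a contour $B$ above $\mathcal D'$ with $A_1\cdot B=1=-A_2\cdot B$, and set
$$\mathcal E=\sum_h\mathcal E_h=\oint_BW_1\,dx-\partial_{12}F .$$
In degree $0$, use continuous branches of $\log Y$, and take the matter term of $\partial_{12}F_0$ to be $-\int_{a_2}^{a_1}\log M\,dx$ along a path in $\mathcal D'$. By Proposition 2, $\mathcal E$ is holomorphic in $M$, even where $M(a_\alpha)=0$ for some $\alpha>2$. By symmetry in the labels, it suffices to show that $\mathcal E_h=0$ for $h\ge2$.

*Step 1. $\mathcal E$ is locally independent of $M$.* The allowed $M$ form a connected set. So it suffices to check this for generic $M$ without zeros on a domain $\overline{\mathcal D}\supset\mathcal D'$ as in §4. By (9) and Proposition 7,
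$$\delta\oint_BW_1dx=\frac1{2\pi i}\oint_{\partial\mathcal D}f\,\partial_{12}W_1\,dx=\delta\partial_{12}F^{\rm inst}-(D^{-1}f)(a_1)+(D^{-1}f)(a_2)=\delta\partial_{12}F .$$
For $h\ge2$, the value $\mathcal E_h$ is also independent of $\mathcal D'$ and $B$, because the class of $B$ is determined modulo $A$-cycles. So $\mathcal E_h$ is a function of $a$ alone.

*Step 2. For $h\ge2$, $\mathcal E_h$ does not change when the rank is raised.* Add a new parameter $a_{N+1}=b$; a translation of $x$ restores $\sum a_\alpha=0$. Take
$$M'=M\,[x-b-\epsilon][x-b+\epsilon]=M\,([x-b]^2-[\epsilon]^2),$$
understood as a Taylor expansion around $M[x-b]^2$.

Since $M'(b+\epsilon)=0$, only tuples with $\lambda^{N+1}=\emptyset$ contribute. For these, each box acquires two new tangent factors, with product $-[c-b-\epsilon][c-b+\epsilon]$. So $Z_\lambda$ is unchanged. Hence $F^{\rm inst}$ is unchanged, and $W_1$ changes by $D^{-1}\log[x-b]$.

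In degree $0$, this says that the two curves coincide above $\mathcal D'$. So the relation between the two functions $W_1$ continues to $B$. The added term is $\iota$-invariant and contributes nothing in positive degree. In $\partial_{12}F^{\rm pert}$, the new vector terms cancel the new matter terms.

Thus the two series $\mathcal E$ agree in degrees $\ge2$. By Step 1, the dependence of $M'$ on $\epsilon$ does not mix their degrees.

*Step 3.* By Step 2, $\mathcal E_h=e_h(a_1-a_2)$, where $e_h(x)$ is the function obtained for $N=2$. It is holomorphic for $[x]\ne0$. For $N=3$, additivity of the derivatives, and of the cycles modulo $A$-cycles, gives
$$e_h(x)+e_h(x')=e_h(x+x').$$
So $e_h$ is linear. In 4d it is homogeneous of degree $1-h$, and in 5d it is $4\pi i$-periodic. In both cases it is zero. $\square$

Write $W(z_J)=W_{|J|}(z_J)$ and $W(z_\emptyset)=F_+$. Since $\oint_{A_\alpha}\nu_i=2\pi i\,\partial_ia_\alpha$, Propositions 7 and 8 say
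$$[W_{n+1}(\,\cdot\,,z_I)]=\partial_iW(z_I)\,\eta_S^i ,\tag{10}$$
where for $n=0$ the terms of degree $0$ and $1$ are omitted.

## 6. Finite generation and the gap

**Lemma 9.** The discriminant in $\mathcal B$ is irreducible, and $\mathcal N$ is a connected dense open subset of it. The monodromy over $\mathcal B^\circ$ is Zariski dense in the symplectic group of $H_1(\Sigma)$. The same holds over $\mathcal N$ for the normalisation of $\Sigma$.

*Proof.* The extreme coefficients of $\Delta$ are $(1-M_{2N})^2$ in 4d and $(1-M_{\pm N})^2$ in 5d. In 4d the next coefficient is $-2(1-M_{2N})M_{2N-1}$. So $u$, $\Delta$ and square roots of these extreme coefficients determine $P$, and then $M=(P^2-\Delta)/4$. These data are arbitrary, provided the square roots are nonzero.

Writing $\Delta=[x-x_0]^2\tilde\Delta$ therefore parametrises the discriminant by an irreducible variety. The set $\mathcal N$ is a nonempty smooth Zariski open subset of it, hence connected.

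The map $(u,M)\mapsto(u,\Delta)$ is a finite covering. So the monodromy contains a nonzero power of the Picard–Lefschetz transvection of each arc joining two roots. Its Zariski closure then contains the one-parameter groups of transvections along a chain of cycles spanning $H_1$. These generate the symplectic group (compare [AC]). Over $\mathcal N$, apply the same argument to the roots of $\tilde\Delta$. $\square$

Symmetric matrices $S$ parametrise an open cell of the Lagrangian Grassmannian. A polynomial relation among the $S^{ij}$ over $\mathbb C(\mathcal B)$ would continue to all monodromy translates of the frame, and these are Zariski dense. So the $S^{ij}$, $i\le j$, are algebraically independent.

**Proposition 10.** For $(h,n)\ne(0,1)$, $W_{h,n}$ is a polynomial in $S$. Its coefficients are rational functions on the $n$-th fibre power of the family of curves over $\mathcal B^\circ$, with poles only on (8). For $h\ge2$ we have $\partial_iF_h\in\mathcal R$.

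*Proof.* By induction, $G=(T^0_{h,I}-R_{h,I})/y$ is a polynomial in $S$ whose coefficients have poles only on (8) and on diagonals. The form $G\,dx$ differs from $W_{h,n+1}dx$ by a holomorphic form. Leave aside $W_{1,1}$, which is explicit. Then the odd part of $G\,dx$ has no residues. By algebraic independence, neither does that of any of its coefficients.

The class of each coefficient depends rationally on $(u,M,z_I)$. It has no pole along a divisor pulled back from $\mathcal B^\circ$, because near generic $z_I$ in any fibre its periods are integrals over fixed cycles. Now
$$W_{h,n+1}\,dx=G\,dx-\langle[G],\eta_S^i\rangle\,\nu_i .$$
So $W_{h,n+1}$ is a polynomial in $S$, and its coefficients have no poles along such divisors. By algebraic independence, any other polar divisor of a coefficient is a polar divisor of $W_{h,n+1}$, and so appears in (8).

Finally, $\partial_iF_h=\langle\nu_i,[W_{h,1}]\rangle$ by (10), and the same argument places this in $\mathcal R$. $\square$

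**Proof of Theorem A(c).** We compute the gap at weak coupling and transport it along $\mathcal N$.

Choose a weak coupling point where $M$ has a single simple zero $\mu$ in $\mathbb D_1$, with $\mu=a_1$, and where $M(a_\alpha)\ne0$ for $\alpha>1$. By Lemma 3, $\Delta$ has one double root $x_0$. We have $M(x_0)\ne0$, since otherwise $4M=P^2-\Delta$ would have a double zero. So this point lies in $\mathcal N$.

Nearby, $Y$ has exactly one zero between $A_0$ and $A_1$, namely $\mu$. The residue theorem and (1) give $t=a_1-\mu$. The function $F_h^{\rm inst}$ is holomorphic here, and the singular part of $F_h^{\rm pert}$ is $-b_h\partial_t^{h-2}\log t$. So
$$\Theta=d_u\big(F_h+b_h\partial_t^{h-2}\log t\big)$$
is holomorphic at this point, in the default frame.

Near any $p\in\mathcal N$, a frame containing $A_0$ is represented by fixed contours avoiding the node. Its period matrix $\Pi(\nu)$ is holomorphic, and $\Pi(\eta)$ is meromorphic. The matrix $\Pi(\nu)$ is invertible at $p$: a form with zero $A_0$-period is holomorphic on the normalisation, where the Riemann relations apply. Hence $S$ is meromorphic near $p$. By Proposition 10, $\Theta$ is meromorphic too, with poles at most on $\mathcal N$.

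Transport the default frame along any path in $\mathcal N$ to $p$. By the identity theorem, the polar part of $\Theta$ remains zero.

Frames containing $A_0$ correspond to Lagrangians in the homology of the normalisation. By Lemma 9, the transported frames are Zariski dense among them. The Taylor coefficients at $p$ of the polar part of $\Theta$ are regular functions of the Lagrangian wherever $\Pi(\nu)$ is invertible at $p$. They therefore vanish for every frame containing $A_0$. $\square$

## 7. The anomaly equation

**Proposition 11.** Let $\sigma^{\alpha\beta}=\sigma^{ij}\,\partial_ia_\alpha\,\partial_ja_\beta$. For $n\ge1$,
$$\partial_\sigma W_n(z_I)=\tfrac12\sigma^{\alpha\beta}\Big(\hbar\,\partial_\alpha\partial_\beta W_n(z_I)+\sum_{J\sqcup J'=I}\partial_\alpha W(z_J)\,\partial_\beta W(z_{J'})\Big).\tag{11}$$

*Proof.* The relations $T_{h,I}-T^0_{h,I}\in\mathcal P$ are polynomial identities in $S$. Differentiating them shows that the left side of (11) is admissible.

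Call the right side $\delta W_n$, and put $\Phi=\sum_J\tau_JW(z_J)$. The definition of $U^\pm$ gives
$$\delta U^\pm=\tfrac12\sigma^{\alpha\beta}\big(\hbar\,\partial_\alpha\partial_\beta U^\pm+\hbar\,\partial_\alpha U^\pm\partial_\beta U^\pm+2\,\partial_\alpha\Phi\,\partial_\beta U^\pm\big).$$
Therefore
$$\delta\mathcal T=\tfrac12\sigma^{\alpha\beta}\big(\hbar\,\partial_\alpha\partial_\beta+2\,\partial_\alpha\Phi\,\partial_\beta\big)\mathcal T .$$
The coefficients of this operator do not depend on $z$, so $\delta W$ is admissible.

Now compare the $A$-periods in $z$ of the two variations of $W_{n+1}(z,z_I)$. Applying $\partial_\sigma$ to (10) shows that those of the left side are the $A$-periods of $-\sigma^{ij}\partial_iW(z_I)\,\nu_j$. On the right side, the only factor containing $z$ with nonzero $A$-periods is $\partial_\beta W_{0,1}(z)$. Since $\partial_jW_{0,1}\,dx=-\nu_j$, it contributes the same periods. Lemma 6 finishes the proof. $\square$

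Pair the case $n=1$ of (11) with $\nu_k$. This pairing commutes with $\partial_\sigma$. In the coordinates $a$, the terms $W_{h,1}$ with $h\ge2$ give derivatives of $F_h$, by Proposition 8. Derivatives of $W_{1,1}$ pair to zero, and so does the holomorphic form $\partial_\beta W_{0,1}dx$. The form $\partial_\alpha\partial_\beta W_{0,1}dx$ gives $C$. **This proves (2).**

**Proof of (a) and (3).** Flatness of the pairing gives $\partial_k\eta^i=\theta_k^{ij}\nu_j-\gamma^i_{kj}\eta^j$ with $\theta$ regular. Since $\partial_k\eta_S^i$ has zero $A$-periods,
$$\partial_kS^{ij}=\theta_k^{ij}-\gamma^i_{kl}S^{lj}-\gamma^j_{kl}S^{il}+S^{il}C_{klm}S^{mj}.$$
So $\partial_k$ preserves $\mathcal R$. Differentiating this formula in $S$ gives
$$\partial_\sigma\partial_kG=\nabla_k(\partial_\sigma G)\qquad(G\in\mathcal R).\tag{12}$$

We check next that $\partial_{\sigma'}H_\sigma$ is symmetric in $\sigma,\sigma'$. Write $F_i,F_{ij},\dots$ for the covariant derivatives of $F_+$. Put $\bar F_{ijl}=F_{ijl}+C_{ijl}$ and $\bar F_{ijlm}=\nabla_m\bar F_{ijl}$. These tensors are symmetric, because $\nabla$ is flat and $C_{\alpha\beta\gamma}=\partial_\alpha\partial_\beta\oint_{B_\gamma}\log Y\,dx$ is symmetric by the Riemann relations. From (2) and $\partial_{\sigma'}\Gamma^m_{ij}=-C_{ijl}\sigma'^{lm}$ we get
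$$\partial_{\sigma'}H_\sigma=\sigma^{ij}\sigma'^{lm}\Big(\tfrac{\hbar^2}4\bar F_{ijlm}+\tfrac\hbar2\big(\bar F_{ijl}F_m+F_i\bar F_{jlm}+F_{il}F_{jm}\big)+F_iF_{jl}F_m\Big),$$
which is symmetric.

So there is $G_h\in\mathcal R$ such that $\partial_\sigma G_h$ is the degree $h$ part of $H_\sigma$. Let $h\ge3$. By (2) and (12), the form $\xi=d_uF_h-d_uG_h$ is independent of $S$. It is a closed regular $1$-form on each fibre $\mathcal B^\circ_M\subset\mathbb C^{N-1}$.

For generic $M$, the first homology of this fibre is generated by small loops around points of $\mathcal N$. Evaluate $\xi$ near such a point in a frame containing $A_0$. By (c) it has a single-valued primitive there. So all its periods vanish. By continuity they vanish for every $M$.

By the algebraic de Rham theorem, $\xi=d_ug$ for a regular function $g$ on $\mathcal B^\circ_M$. Then $\widehat F_h=G_h+g$ satisfies (a) and (3). $\square$

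**Proof of (d).** Suppose two closed forms with coefficients in $\mathcal R$ satisfy (2) in degree $h$, with the same lower terms, and satisfy the gap. Their difference is independent of $S$ and has no pole on $\mathcal N$. By Lemma 9 it is regular on $\mathcal B$. So it equals $d_ug$ with $g\in\mathcal O(\mathcal B)$, a polynomial in $u$.

The Taylor coefficients in $M$ of $F^{\rm inst}_h$, $h\ge2$, are bounded as $a\to\infty$ in a generic real direction. In 4d they are homogeneous in $a$ of degree at most $2-h$. In 5d, a box of $\lambda^\alpha$ contributes to $Z_\lambda$ a factor of size at most a constant times
$$\exp\Big(N|\operatorname{Re}a_\alpha|-\sum_\beta|\operatorname{Re}(a_\alpha-a_\beta)|\Big)\le1 .$$
If $d_ug\ne0$, consider the lowest order in $M$ at which $g$ depends on $u$. In that order, $g(u(a,M),M)$ is a nonconstant polynomial in $a$ (4d), or a nonconstant Laurent polynomial in the $e^{a_\alpha}$ (5d). It is unbounded in some generic direction. So boundedness fixes $d_ug$.

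For odd $h\ge3$ we have $b_h=0$, and by induction the right side of (2) vanishes in degree $h$. The uniqueness just proved gives $d_uF_h=0$.

Finally, by (5) and Lemma 4, $q\partial_qF_1$ is $-\epsilon/2$ times the sum of the roots $x$ of $\Delta$. This sum depends only on $M$. The proof of Theorem A is complete. $\square$

## 8. Local $\mathbb P^2$

Take the 5d theory with $N=2$ and $M=qX$, which is local $\mathbb F_1$. Put $Q_F=e^{-2a_1}$ and $Q_B=-qe^{-a_1}$. For even $h\ge4$, $F_h$ is a power series in $Q_B,Q_F$. Let $F_h^{\mathbb P^2}$ be the sum of its terms that are powers of $Q=Q_BQ_F$. These terms correspond to the curve classes pulled back from $\mathbb P^2$.

This is the blow-down description of refined local $\mathbb P^2$ used with the refined vertex [IKV]. I do not prove that it equals the intrinsic stable pair series of $K_{\mathbb P^2}$ (compare [Zh]) or the Gromov–Witten series of [BS].

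Put $q=m^{-3/2}$, and replace $X$ by $m^{1/2}X$ and $Y$ by $m^{-1/2}Y$. With $v$ a suitable multiple of $u$, the curve becomes
$$Y+X/Y=mX+X^{-1}-v,\qquad \nu=\frac{dX}{\sqrt{(mX^2-vX+1)^2-4X^3}} .$$
At $m=0$ this is the mirror curve of local $\mathbb P^2$, which is smooth for $v^3\ne27$. Choose $\eta$ regular there too.

**Theorem B.** For even $h\ge4$, $F_h^{\mathbb P^2}$ is the large-$v$ expansion of an element of $\mathbb C[v,(v^3-27)^{-1}][S]$. These elements satisfy (3), with $F_2$ replaced by its limit constructed below, and they satisfy the gap at $v^3=27$. These properties and vanishing at $Q=0$ determine them recursively.

Regularity of the coefficients at $v=0$ is the orbifold regularity of [HK].

*Proof.* The nodes satisfy $X=Y^2$ and $mY^4-Y^3-1=0$. For small $m\ne0$ there are four singular fibres, all in $\mathcal N$. Three lie near $v^3=27$, and the fourth is at $v_4\approx-1/m$.

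Fix a large $r$. For $|v|>r$, take the branch $Y\approx-v$ on $|X|=1$, and let $\tilde a$ be the mean of $\log(-Y)$ on this circle. The circle continues the default frame, and $\tilde a=a_1+\frac12\log m$. The function $e^{-\tilde a}$ is a coordinate on $r<|v|\le\infty$, and it is holomorphic at $m=0$.

The discriminant is a monomial times a unit near $Q_B=Q_F=0$. So Theorem A(a) shows that the expansion of $\partial_vF_h$ in $Q_B,Q_F$ converges there. It is therefore valid for every $m\neq0$ once $v$ is large.

Put $e^t=-me^{\tilde a}=Q_B^{-1}$. At $v=v_4$ the node is at $X\approx m^{-2}$, and the other two branch points lie in $|X|<1$. So our circle is homologous to the vanishing cycle. Moreover, $Y$ extends without zeros to $1\le|X|<\infty$. At infinity the two branches behave like $mX$ and $1/m$. Ours has winding number zero, so it tends to $1/m$. Hence $e^{\tilde a}=-1/m$ at $v_4$, and $t$ is the vanishing period there.

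By Theorem A(c), for even $h\ge2$ the function
$$G_h=\partial_v\big(F_h+b_h\partial_t^{h-2}\log(1-e^t)\big)$$
is holomorphic on $|v|>r$. It vanishes at $v=\infty$.

We claim that $G_h$ is holomorphic at $m=0$. We also claim that the coefficients of $\partial_vF_h$, as a polynomial in $S$, are holomorphic at $m=0$ for $|v|<2r$, away from the three nearby singular fibres.

Argue by induction on $h$. Equation (2) proves the claim for all coefficients except the constant one, $f(v)$. The gap determines the polar parts of $f$ at the three singular fibres, holomorphically in $m$. Subtract these polar parts to get a function $f_0$ holomorphic on $|v|<2r$.

On the annulus $r<|v|<2r$, the difference $G_h-f_0$ is now known to be holomorphic at $m=0$. The negative and nonnegative parts of its Laurent series are $G_h$ and $-f_0$. So both are holomorphic at $m=0$, which proves the claims.

At $m=0$, the correction $\log(1-e^t)$ vanishes. The identity on the annulus then extends $f_0$ to an entire function with at most a pole at $\infty$, so $f_0$ is a polynomial. Thus the limit of $\partial_vF_h$ lies in $\mathbb C[v,(v^3-27)^{-1}][S]$. Equation (2) and the gap pass to the limit. For $h\ge4$, the argument of §7 gives a primitive in the same ring satisfying (3).

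For $h\ge4$, the correction term in $G_h$ is the derivative of a series in $Q_B$ alone. Since
$$Q_B^iQ_F^j=\pm\, m^{j-i}e^{-(i+2j)\tilde a},$$
the value of $G_h$ at $m=0$ is $\partial_vF_h^{\mathbb P^2}$.

Finally, two solutions with the same lower terms differ by a polynomial in $v$ that vanishes at infinity, and so they are equal. $\square$
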